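\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sT}{\mathsf T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
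\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Massless Dirac operators in arbitrary potentials:\\ absence of gaps and of Anderson localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether a potential can turn a massless Dirac cone into an insulator. The operators are first-order elliptic systems $H$ on $L^2(\R^d;\C^n)$, $d=2,3$, with an arbitrary locally bounded potential. For $d=2$, we assume a fermionic time-reversal symmetry and an occupied projector of odd rank at infinite momentum. For $d=3$, we assume that this projector has a nonzero Chern number. This covers $\sigma\cdot D+V$ for every locally bounded real function $V$.

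We prove the exact identity
\[
 \bigl\|[(H-z)^{-1},S]\bigr\|=\frac1{\Im z},\qquad \Im z>0,
\]
where $S$ is Clifford multiplication by the radial direction from any point. It follows that the spectrum is the whole real line, which answers a question of Schmidt and Umeda, and that dynamical localization fails in every energy interval and for every potential. For stationary random potentials, the time-averaged $d$-th moment of the displacement grows at least linearly, at a rate that does not depend on the disorder. In the plane, transport is thus at least diffusive at all energies. For the Weyl operator in a constant magnetic field, we also show that the absolutely continuous spectrum is almost surely $\R$, for bounded ergodic potentials of any strength.
\end{abstract}

\section{Introduction}\label{sec:intro}
This paper studies how robust conduction is in media governed by a massless Dirac equation. In the plane, the operator
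\begin{equation}\label{eq:Dirac}
 H=\sigma\cdot D+V(x),\qquad D=-i\nabla,
\end{equation}
describes electrons in an electrostatic potential $V$, on the surface of a strong topological insulator or in one valley of graphene. In three dimensions, it describes a Weyl node. A potential can stop the transport of a Schr\"odinger particle in two ways: it can open a spectral gap, or it can localize the states. Neither is expected for \eqref{eq:Dirac}. Field-theoretic arguments and simulations predict that a single two-dimensional cone conducts at every energy, however strong the scalar disorder \cite{OGM,BTBB,NKR,RMOF}.

For a random potential, we measure transport by the time-averaged moment
\begin{equation}\label{eq:moment}
 M_f(T)=\frac1T\int_0^\infty e^{-t/T}\;\E\int_{Q}\int_{\R^d}|x-y|^d\,|K_t(x,y)|^2\,dx\,dy\,dt .
\end{equation}
Here $K_t$ is the kernel of $e^{-itH}f(H)$, the function $f$ selects an energy window, and $Q=[0,1)^d$. Dynamical localization keeps $M_f$ bounded \cite{GK}. For $d=2$, $M_f$ is the mean square displacement, and diffusion corresponds to $M_f(T)\sim T$.

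Rigorous results on \eqref{eq:Dirac} with a general potential are few. The spectrum is $\R$ for radial potentials \cite{Sch}, and under conditions that hold, for instance, when $V$ is nearly constant on a sequence of large regions \cite{SU}. Schmidt and Umeda \cite{SU} single out the existence of spectral gaps as an open question. For random potentials, localization near the band edges is known when the unperturbed Dirac operator has a gap \cite{BCZ}. We know of no earlier proof of the predicted absence of localization for \eqref{eq:Dirac}.

Our starting point is an idea of Bal \cite{Bal}. For a gapped differential system, he shows that the fractional part of the Hall invariant is fixed by the occupied projector $E^\infty$ at infinite momentum. For an elliptic system, no lower-order term can change $E^\infty$. He computes the invariant by deforming the symbol to a reference, using the first two homotopy groups of the Grassmannian. For a Dirac cone the result is a half-integer, whereas time-reversal symmetry would force it to vanish. This suggests that $E^\infty$ obstructs insulating behavior altogether. To make use of this without a gap or translation invariance, we attach to $E^\infty$ an index that is defined at \emph{every nonreal} energy, and we compute it by the same kind of deformation.

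The main result (Theorem~\ref{thm:main}) is the identity
\begin{equation}\label{eq:main}
 \bigl\|[(H-z)^{-1},S]\bigr\|=\frac1{\Im z},\qquad S=\sum_{j=1}^d\frac{(x-x_0)_j}{|x-x_0|}\,\tau_j ,
\end{equation}
where the $\tau_j$ are Pauli matrices on an auxiliary copy of $\C^2$. It holds for all $\Im z>0$, all $x_0\in\R^d$ and all locally bounded $V$. The left-hand side can never exceed $1/\Im z$, so the resolvent is as far from commuting with $S$ as it can be. This excludes gaps (Corollary~\ref{cor:gap}). It also excludes dynamical localization, for each potential individually (Theorem~\ref{thm:transport}). For stationary random potentials, it gives
\[
 M_f(T)\ge \tfrac15c_d\,\norm f_{L^2}^2\,T\qquad\text{for }T\ge T_0(f),
\]
where $c_d>0$ depends only on the dimension (Corollary~\ref{cor:random}). In a constant magnetic field in $\R^3$, the lowest Landau level gives a related index a positive density per unit area. This yields absolutely continuous spectrum at any strength of the disorder (Theorem~\ref{thm:ac}).

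Behind \eqref{eq:main} is a square-integrable solution of $(H-\Re z)\Psi=\pm i(\Im z)S\Psi$. Its existence is forced by the index, and its spatial extent is controlled uniformly in $V$. A decomposition of space into cones then converts \eqref{eq:main} into a lower bound on the kernel of the resolvent.

\smallskip
\noindent\textbf{Related work and outline.} The equation for $\Psi$ is not new. For $d=2$, it is the vortex equation of Jackiw and Rossi \cite{JR}, whose zero mode is the Majorana state of Fu and Kane \cite{FK}. For $d=3$, it is of Callias type \cite{Callias}. Similar operators count Dirac and Weyl points in \cite{SBS}. The index modulo two comes from \cite{AS}; see also \cite{SB}. That an index can prevent gaps goes back to Vafa and Witten \cite{VW} and to coarse index theory \cite{Roe}, and for $d=3$ and bounded $V$ we claim no novelty for the absence of gaps. The link between commutators with $S$ and localization comes from the theory of the quantum Hall effect \cite{BES,AG}.

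The closest dynamical result is that of Germinet, Klein and Schenker \cite{GKS}. They show that each band of the random Landau Hamiltonian contains some energy with transport exponent at least $\frac14$; see \cite{BOV,PRR} for Chern insulators. Our planar bound corresponds to the diffusive exponent $\frac12$ and holds at all energies. For boundaries and interfaces of topological lattice models, localization estimates are excluded in \cite{PSB,Stoiber}. An index produces absolutely continuous spectrum for one-dimensional edges in \cite{ABJ,BW}, and Theorem~\ref{thm:ac} is a bulk analog. Its physical mechanism is the chiral Landau level \cite{NN}, which is absent from the Anderson model, where extended states at weak disorder were recently announced \cite{OA}.

Section~\ref{sec:results} states the results. Section~\ref{sec:index} defines the index, computes it from $E^\infty$, and gives examples. Section~\ref{sec:zero} proves \eqref{eq:main}, section~\ref{sec:transport} derives the transport bounds, and section~\ref{sec:field} treats the magnetized Weyl operator. Routine facts on domains and compactness are in Appendix~\ref{sec:app}.

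\smallskip
\noindent\textbf{Notation.} We write $z=\lambda+i\eta$ with $\eta>0$, $G=G(z)=(H-z)^{-1}$, and $\jp x=(1+|x|^2)^{1/2}$. Inner products are antilinear in the first argument. The Schatten classes are $\mathfrak S_p$, with Hilbert--Schmidt norm $\norm\cdot_2$. For a matrix kernel, $|X(x,y)|$ is the Hilbert--Schmidt norm of the matrix. The Pauli matrices are $\sigma_j$, and $\Gr_q(\C^n)$ is the set of orthogonal projections of rank $q$.

\section{Setting and main results}\label{sec:results}
\subsection{Operators and hypotheses}
Let $d\in\{2,3\}$. On $\cH=L^2(\R^d;\C^n)$, we consider
\begin{equation}\label{eq:H}
 H=\frac12\sum_{j=1}^d\bigl(A_j(x)D_j+D_jA_j(x)\bigr)+V(x),\qquad a(x,k):=\sum_{j=1}^dA_j(x)k_j .
\end{equation}
Following \cite{Bal}, the \emph{occupied projector at infinite momentum} is
\[
 E^\infty(x,\theta)=\one_{(-\infty,0)}(a(x,\theta)),\qquad\theta\in S^{d-1}.
\]
When $a$ is elliptic, its rank $q$ is constant, and $n=2q$ since $a$ is odd in $\theta$.

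\begin{hypothesis}[{\bf A}]
(A1) The $A_j$ are smooth and Hermitian, $a(x,k)$ is invertible for $k\ne0$, and $\norm{a(x,k)}\le v|k|$ for some $v<\infty$. The potential $V$ is Hermitian, measurable and locally bounded.
\\[2pt]
(A2) If $d=2$, then $q$ is odd, and there is an antiunitary map $\sT$ of $\C^n$ such that $\sT^2=-1$, $\sT A_j\sT^{-1}=-A_j$ and $\sT V\sT^{-1}=V$. If $d=3$, the Chern number $c$ of $E^\infty(x,\cdot)$ over $S^2$ is nonzero.
\end{hypothesis}

We assume no uniform ellipticity and no bound on the growth of $V$. Under (A1), $H$ is essentially self-adjoint on $C_c^\infty$, and the kernels used below exist (Lemma~\ref{lem:basic}). For $d=2$, the pointwise action of $\sT$ commutes with $H$. The operator \eqref{eq:Dirac} satisfies (A) for every locally bounded real function $V$ (Examples~\ref{ex}).

\subsection{The main result and the spectrum}
Fix $x_0\in\R^d$ and let $\hat x=(x-x_0)/|x-x_0|$. On $\cH\otimes\C^2$, we set $\tau_j=1\otimes\sigma_j$ and $S=\sum_{j\le d}\hat x_j\tau_j$, which is self-adjoint and unitary. Operators on $\cH$ act on the first factor.

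\begin{theorem}[zero modes and the resolvent identity]\label{thm:main}
Assume (A). For all $x_0\in\R^d$, $\lambda\in\R$ and $\eta>0$, there are a sign $\epsilon$ and a unit vector $\Psi\in\cD(H)\otimes\C^2$ such that
\begin{equation}\label{eq:zero}
 (H-\lambda)\Psi=i\epsilon\eta S\Psi,\qquad \int_{|x-x_0|\ge r}|\Psi|^2\,dx\le\frac{3dv}{\eta r}\quad\text{for all }r>0 .
\end{equation}
Moreover, $\norm{[G(\lambda+i\eta),S]}=1/\eta$.
\end{theorem}

\begin{corollary}[absence of gaps]\label{cor:gap}
Assume (A). Then $\spec H=\R$. More precisely, for every $\lambda\in\R$ and every ball of radius $R$, there is a unit vector $\psi\in\cD(H)$ supported in that ball with $\norm{(H-\lambda)\psi}\le54v/R$.
\end{corollary}
Both statements are proved in section~\ref{sec:zero}. The corollary settles the question of \cite{SU}, for all locally bounded potentials, in dimensions two and three.

\subsection{Transport}
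Let $\cR(x_0)=\{(x,y):|y-x_0|\le24d\,|x-y|\}$. A pair $(x,y)$ lies in this set when the displacement from $y$ to $x$ is at least a fixed fraction of the distance from $y$ to $x_0$.

\begin{theorem}[absence of localization]\label{thm:transport}
Assume (A), and let $x_0\in\R^d$.
\\[1mm]
(a) For all $\lambda\in\R$ and $\eta>0$,
\[
 \eta^2\iint_{\cR(x_0)}|G(\lambda+i\eta;x,y)|^2\,dx\,dy\ge\frac1{(8d)^2}.
\]
(b) Let $f\in C_c(\R)$. There is $T_0$, depending only on $f$, such that for $T\ge T_0$,
\[
 \frac1T\int_0^\infty e^{-t/T}\iint_{\cR(x_0)}|K_t(x,y)|^2\,dx\,dy\,dt\ge\frac{\norm f_{L^2}^2}{5(8d)^2}\,T .
\]
(c) If $f\ne0$, there are no constants $C$, $p\ge0$ and $s>p+d$ such that
\begin{equation}\label{eq:SUDL}
 \sup_t\norm{\one_{Q+\gamma}\,e^{-itH}f(H)\,\one_{Q+\gamma'}}_2\le C\jp{\gamma'}^p\jp{\gamma-\gamma'}^{-s},\qquad\gamma,\gamma'\in\Z^d .
\end{equation}
\end{theorem}
The bound \eqref{eq:SUDL} is a weak, polynomial form of the semi-uniform dynamical localization that holds almost surely in the localized regime of random operators. Here it fails for every potential.

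We call a random operator of the form \eqref{eq:H} \emph{stationary} if its coefficients are jointly measurable and its law is invariant under translations by $\Z^d$, up to gauge transformations. Let $c_d=\bigl((8d)^2(24d)^d\,b_d\bigr)^{-1}$, where $b_d$ is the volume of the unit ball.

\begin{corollary}[random potentials]\label{cor:random}
Let $H$ be stationary and satisfy (A) almost surely. For all $\lambda\in\R$ and $\eta>0$,
\begin{equation}\label{eq:cond}
 \eta^2\,\E\int_Q\int_{\R^d}|x-y|^d\,|G(\lambda+i\eta;x,y)|^2\,dx\,dy\ge c_d .
\end{equation}
For $f\in C_c(\R)$ and $T\ge T_0(f)$, we have $M_f(T)\ge\frac15c_d\norm f^2_{L^2}T$.
\end{corollary}
The proofs are in section~\ref{sec:transport}. They use no independence and no regularity of the law of the potential. For $d=2$, the left-hand side of \eqref{eq:cond} is, up to normalization, the Kubo--Greenwood conductivity at broadening $\eta$. A Dirac cone therefore has a positive minimal conductivity, uniformly in the energy and in the disorder. We have not tried to optimize $c_d$.

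\subsection{The Weyl operator in a magnetic field}
Let $d=3$, $b\ne0$ and $\mathbf A=(-bx_2,0,0)$. We consider
\begin{equation}\label{eq:Weyl}
 H_\omega=\sigma\cdot(D-\mathbf A)+V_\omega(x),
\end{equation}
where $V_\omega$ is a jointly measurable and uniformly bounded Hermitian $2\times2$ potential, ergodic under the translations by $\Z^2\times\{0\}$. An example is $V_\omega=g\sum_{\gamma\in\Z^3}\omega_\gamma u(x-\gamma)$, with bounded i.i.d.\ real $\omega_\gamma$, a bounded compactly supported real $u$, and any $g\in\R$.

\begin{theorem}[extended states]\label{thm:ac}
Let $\Lambda=[0,1)^2\times[-1,1]$. For every bounded Borel set $\Delta\subset\R$,
\begin{equation}\label{eq:ac}
 \E\Tr\bigl(\one_\Lambda\,\one_\Delta(H_\omega)P_{\rm ac}(H_\omega)\,\one_\Lambda\bigr)\ge\frac{|b|}{18\pi^2}\,|\Delta| .
\end{equation}
Almost surely, the essential support of the absolutely continuous spectrum of $H_\omega$ is $\R$.
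\end{theorem}
We prove this in section~\ref{sec:field}. The theorem does not exclude coexisting singular spectrum. Without a field, our results are dynamical and we do not determine the spectral type.

\section{Computation of the invariant and examples}\label{sec:index}
For a self-adjoint operator $H$ and a self-adjoint unitary $S$ on the same Hilbert space, we set
\begin{equation}\label{eq:F}
 W=1+2i\eta G=(H-\bar z)(H-z)^{-1},\qquad\Pi=\tfrac12(1-S),\qquad F=\Pi W\Pi|_{\Ran\Pi}.
\end{equation}
The operator $W$ is unitary.

\begin{lemma}\label{lem:kernel}
The map $G(z)$ is a bijection from $\ker F$ onto $\ker(H-\lambda-i\eta S)$, with inverse $-2i\eta\Pi$. The map $G(\bar z)$ is a bijection from $\ker F^*$ onto $\ker(H-\lambda+i\eta S)$. If one of these kernels is nontrivial, then $\norm{[G,S]}=1/\eta$.
\end{lemma}
\begin{proof}
We have $H-\lambda-i\eta S=H-z+2i\eta\Pi$, so that
\[
 (H-\lambda-i\eta S)G(z)=(1-\Pi)+\Pi W,\qquad (H-\lambda+i\eta S)G(\bar z)=(1-\Pi)+\Pi W^* .
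\]
This gives the bijections and the inverse. Next, $2\eta\norm{[G,S]}=\norm{[W,S]}\le2$. If $\phi\in\ker F$, then $S\phi=-\phi$ and $SW\phi=W\phi$. Hence $[W,S]\phi=-2W\phi$, and equality holds if $\phi\neq0$. For $\ker F^*$, we argue with $W^*$.
\end{proof}

We now return to $S=\sum\hat x_j\tau_j$, with $x_0=0$. A unitary $W$ on $\cH$ is \emph{admissible} if all the commutators $[W,\hat x_j]$ are compact and, for $d=2$, if $\sT W\sT^{-1}=W^*$. Then $F=\Pi W\Pi|_{\Ran\Pi}$ is unitary modulo compact operators, hence Fredholm. We define
\[
 \nu(W)=\dim\ker F\bmod2\quad(d=2),\qquad \nu(W)=\dim\ker F-\dim\ker F^*\quad(d=3).
\]
Under (A), the operator $W$ of \eqref{eq:F} is admissible for every $z$, by Lemma~\ref{lem:basic}(c). No gap is involved.

\begin{lemma}\label{lem:stable}
The index $\nu$ is additive under direct sums and constant along norm-continuous paths of admissible unitaries.
\end{lemma}
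\begin{proof}
Only the constancy for $d=2$ needs an argument, which we recall from \cite{AS,SB}. Let $\mathsf K$ be complex conjugation on $\C^2$, and let $\cJ=\sT\otimes\sigma_1\mathsf K$. Then $\cJ^2=-1$, and $\cJ$ commutes with $\tau_1$ and $\tau_2$, hence with $\Pi$. Therefore $\cJ F\cJ^{-1}=F^*$, and the antilinear map $\cJ F$ satisfies $(\cJ F)^2=-F^*F$. It preserves each eigenspace of $F^*F$. On the eigenspace of an eigenvalue $\mu>0$ its square is $-\mu$, so that this space has even dimension if it is finite-dimensional. Under a small perturbation of $F$, the total multiplicity of the spectrum of $F^*F$ near $0$ is unchanged. So is the parity of $\dim\ker F$.
\end{proof}

\begin{proposition}[the index is determined at infinite momentum]\label{prop:index}
Let $H=a(D)$ have constant coefficients and satisfy (A), and let $z=i$. Then $\nu(W)=q\bmod2$ for $d=2$, and $|\nu(W)|=|c|$ for $d=3$. In particular, $\nu(W)\ne0$.
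\end{proposition}
\begin{proof}
\emph{Step 1: the reference symbol $\sigma\cdot k$.} Let $L_\pm=\sigma\cdot D\mp iS$ on $H^1(\R^d;\C^2\otimes\C^2)$, and let
\[
 N(\hat x)=\sum_{j,l\le d}(\delta_{jl}-\hat x_j\hat x_l)\,\sigma_j\tau_l .
\]
In an orthonormal basis of $\hat x^\perp$, this is a sum of $d-1$ unitary matrices, so that $\norm N\le d-1$. For $\Psi\in C_c^\infty$, integration by parts gives
\begin{align*}
 \norm{L_\pm\Psi}^2&=\norm{\nabla\Psi}^2+\norm\Psi^2\mp\int|x|^{-1}\ip\Psi{N\Psi}\,dx,\\
 \norm{(\nabla+\hat x)\Psi}^2&=\norm{\nabla\Psi}^2+\norm\Psi^2-(d-1)\int|x|^{-1}|\Psi|^2\,dx .
\end{align*}
Hence $\norm{L_\pm\Psi}\ge\norm{(\nabla+\hat x)\Psi}$, and this extends to $H^1$ by density. Every element of $\ker L_\pm$ is thus of the form $e^{-|x|}\xi$ with $\xi$ constant. Since
\[
 L_\pm(e^{-|x|}\xi)=ie^{-|x|}\sum_j\hat x_j(\sigma_j\mp\tau_j)\xi ,
\]
the remaining condition is $\sigma_j\tau_j\xi=\pm\xi$ for all $j\le d$. The matrices $\sigma_1\tau_1$ and $\sigma_2\tau_2$ commute, their four joint eigenspaces are lines, and their product is $-\sigma_3\tau_3$. For $d=2$, we obtain $\dim\ker L_+=1$. For $d=3$, we obtain $\dim\ker L_+=0$ and $\dim\ker L_-=1$. By Lemma~\ref{lem:kernel}, $\nu=1$ for $d=2$ and $\nu=-1$ for $d=3$. For $d=3$, the symbol $-\sigma\cdot k$ exchanges the two kernels and has $\nu=+1$.

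\emph{Step 2: reduction to $E^\infty$.} Consider the Fourier multipliers with symbols $|k|\,g(k/|k|)$, where $g$ is continuous, Hermitian and invertible on the sphere. For $d=2$, we also require $g(-\theta)=\sT g(\theta)\sT^{-1}$. The symbol of $W-1$ is then continuous and vanishes at infinity, so that $W$ is admissible by Lemma~\ref{lem:basic}(c). It depends continuously on $g$ in norm. Interpolating linearly between $a(\theta)$ and its sign, we may replace $a(\theta)$ by $1-2E^\infty(\theta)$. Thus $\nu$ depends only on the homotopy class of $E^\infty$, within the symmetric maps when $d=2$.

\emph{Step 3: $d=2$.} A symmetric loop is the same as a path $e:[0,\pi]\to\Gr_q(\C^n)$ with $e(\pi)=\sT e(0)\sT^{-1}$. Given two such paths, we join their initial points by a path, and their endpoints by the conjugate of that path under $\sT$. The four paths form a loop, which bounds a square because $\Gr_q(\C^n)$ is simply connected \cite[\S4.2]{Hatcher}. Hence all symmetric loops are homotopic. Since $\sT^2=-1$, there is an orthonormal basis in which $\sT$ is the direct sum of $q$ copies of $i\sigma_2\mathsf K$. The sum of $q$ copies of $\sigma\cdot k$ is then symmetric, and Step~1 gives $\nu=q\bmod2$.

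\emph{Step 4: $d=3$.} Homotopy classes of maps from $S^2$ to a nontrivial complex Grassmannian are classified by the Chern number \cite[\S4.2]{Hatcher}. The constant projection $E_0=\operatorname{diag}(1,0)$ corresponds to the operators $\pm|D|$. It has $\nu=0$, because the real part of $\ip\Psi{(|D|\pm iS)\Psi}$ is positive for $\Psi\ne0$. Let $E_1$ be the occupied projector of $\sigma\cdot k$ or of $-\sigma\cdot k$, chosen so that its Chern number is $\sgn c$. The maps
\[
 E^\infty\oplus E_0^{\oplus|c|}\qquad\text{and}\qquad E_1^{\oplus|c|}\oplus E_0^{\oplus q}
\]
take values in the same Grassmannian and have the same Chern number. They are homotopic, and Step~1 gives $|\nu|=|c|$.
\end{proof}

\begin{remark}
For $d=2$, time reversal forces the Berry phase of $E^\infty$ to lie in $\pi\Z$. By Step~3, it equals $\pi q$ modulo $2\pi$. An odd rank is therefore exactly the case in which the Hall invariant of \cite{Bal} is a half-integer.
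\end{remark}

\begin{examples}\label{ex}
\emph{Dirac cones in the plane.} The operator \eqref{eq:Dirac} satisfies (A) with $q=1$ and $\sT=i\sigma_2\mathsf K$. Alloy-type potentials, Poisson potentials with a bounded compactly supported profile, and continuous stationary Gaussian fields are all covered by Corollary~\ref{cor:random}. One may replace $\sigma_j$ by $\sum_le_{jl}(x)\sigma_l$, with $e$ real, smooth, bounded and invertible, which models a variable velocity or a curved surface. One may also couple any odd number of cones by a potential that commutes with $\sT$.
\\[2mm]
\emph{Weyl and Dirac operators in space.} For $\pm\sigma\cdot D+V$, we have $|c|=1$, and $V$ may be any locally bounded Hermitian matrix, including a vector potential. The four-component massless Dirac operator with a scalar potential is unitarily equivalent to $(\sigma\cdot D+V)\oplus(-\sigma\cdot D+V)$. Our results apply to each summand.
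\\[2mm]
\emph{The hypotheses are needed.} For $d=2$, the term $m\sigma_3$ breaks time reversal and opens the gap $(-|m|,|m|)$. For two cones, so does $m\,\sigma_3\otimes\sigma_2$, which commutes with $\sT$. For $d=3$ and $c=0$, the usual mass term does the same for the four-component Dirac operator.
\\[2mm]
\emph{The order of the resolvent bound is optimal.} For $H=\sigma\cdot D$ and $\lambda=0$, the left-hand side of \eqref{eq:cond} is finite and, by scaling, independent of $\eta$.
\end{examples}

\section{Zero modes and the resolvent identity}\label{sec:zero}
We pass from constant coefficients to general ones by a homotopy inside a large ball, followed by a limit. The limit is controlled by the next lemma, in which the potential does not appear.

\begin{lemma}\label{lem:tail}
Assume (A1), and let $\Psi\in\cD(H)\otimes\C^2$ be a unit vector with $(H-\lambda)\Psi=i\epsilon\eta S\Psi$, where $\epsilon=\pm1$. Then $\Psi$ satisfies the inequality in \eqref{eq:zero}.
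\end{lemma}
\begin{proof}
Let $\Phi$ be a bounded, Lipschitz and Hermitian matrix function that commutes with $S$ and with the coefficients of $H$. It preserves the domain, and $i[H,\Phi]=\sum_jA_j\partial_j\Phi$. Expanding $\ip\Psi{i[H-\lambda,\Phi]\Psi}$ and using the equation, we find
\begin{equation}\label{eq:virial}
 2\epsilon\eta\,\ip\Psi{\Phi S\Psi}=\sum_j\ip\Psi{A_j(\partial_j\Phi)\Psi}.
\end{equation}
We take $\Phi=\zeta S$, where $0\le\zeta\le1$, $\zeta=0$ for $|x-x_0|\le r/2$, $\zeta=1$ for $|x-x_0|\ge r$, and $|\nabla\zeta|\le4/r$. Since $\norm{\partial_jS}\le|x-x_0|^{-1}$, we have $\norm{\partial_j\Phi}\le6/r$. Also $\norm{A_j}\le v$. Hence $2\eta\int\zeta|\Psi|^2\le6dv/r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $x_0=0$.

\emph{Step 1: truncated operators.} Let $\chi\in C_c^\infty(\R^d)$ be real and equal to $1$ on the unit ball. For $R\ge1$ and $t\in[0,1]$, let $H_{R,t}$ be the operator \eqref{eq:H} with coefficients
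\[
 A_j\bigl(t\chi(x/R)\,x\bigr),\qquad t\,\one_{|x|\le R}\,V(x).
\]
It satisfies (A) with the same $v$, and it has constant coefficients outside a compact set. Its domain is therefore $H^1$. For fixed $R$, the map $t\mapsto H_{R,t}$ is continuous in the norm of operators from $H^1$ to $L^2$. The corresponding unitaries $W$ are thus admissible and norm continuous in $(t,z)$.

The operator $H_{R,0}=a(0,D)$ has constant coefficients. By Proposition~\ref{prop:index} and Lemma~\ref{lem:stable}, $\nu(W)\ne0$ for $H_{R,1}$ and every $z$. By Lemma~\ref{lem:kernel}, there are a sign $\epsilon_R$ and a unit vector $\Psi_R$ with $(H_{R,1}-\lambda)\Psi_R=i\epsilon_R\eta S\Psi_R$.

\emph{Step 2: the limit $R\to\infty$.} Along a sequence $R\to\infty$, the sign $\epsilon_R=\epsilon$ is constant. On $\{|x|<R\}$, the operators $H_{R,1}$ and $H$ coincide. By interior elliptic estimates, the $\Psi_R$ are bounded in $H^1$ on every fixed ball for $R$ large. By Lemma~\ref{lem:tail}, their tails are uniformly small in $L^2$. Rellich's theorem then gives a subsequence converging in $L^2$ to a unit vector $\Psi$.

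The limit solves $(H-\lambda)\Psi=i\epsilon\eta S\Psi$ in the sense of distributions. In particular $H\Psi\in L^2$, so that $\Psi\in\cD(H)\otimes\C^2$ by Lemma~\ref{lem:basic}(a). Lemma~\ref{lem:tail} completes the proof of \eqref{eq:zero}, and Lemma~\ref{lem:kernel} gives $\norm{[G,S]}=1/\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $x_0$ be the center of the ball, and take $\Psi$ as in \eqref{eq:zero} with $\eta=12dv/R$. At least half of its mass lies in $\{|x-x_0|\le R/2\}$. Let $0\le\zeta\le1$ be equal to $1$ there and to $0$ outside the ball, with $|\nabla\zeta|\le2/R$. Then
\[
 \norm{\zeta\Psi}\ge2^{-1/2},\qquad\norm{(H-\lambda)\zeta\Psi}\le\eta+2v/R\le38v/R .
\]
One of the two components of $\zeta\Psi$, once normalized, is the required vector, since $38\sqrt2<54$. Letting $R\to\infty$ gives $\lambda\in\spec H$.
\end{proof}

\section{Kernel bounds and transport}\label{sec:transport}
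An operator that only connects nearby directions almost commutes with $S$. We use the following quantitative form of this fact.

\begin{lemma}\label{lem:cones}
Let $X$ be a bounded operator on $\cH$ whose kernel is locally square integrable off the diagonal. If $\norm{[X,S]}\ge\beta\ge\frac12\norm X$, then
\[
 \iint_{\cR(x_0)}|X(x,y)|^2\,dx\,dy\ge\frac{\beta^2}{(8d)^2}.
\]
\end{lemma}
\begin{proof}
We may assume that the integral is finite. There is $j$ with $\norm{[\hat x_j,X]}\ge\beta/d$. Let $h=1/(12d)$, let $\chi_m$ be the indicator function of the cone $\{mh\le\hat x_j<(m+1)h\}$, and let $g=\sum_m(m+\frac12)h\chi_m$. The sum is finite, and $|\hat x_j-g|\le h/2$. We write
\[
 [\hat x_j,X]=[\hat x_j-g,X]+h\sum_m\chi_{m+1}X\chi_m-h\sum_m\chi_{m-1}X\chi_m+Y,\qquad Y=\sum_{|m-l|\ge2}(m-l)h\,\chi_mX\chi_l .
\]
Each of the first three terms has norm at most $h\norm X$, the two sums being orthogonal direct sums. Hence
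\[
 \norm Y\ge\frac\beta d-3h\norm X\ge\frac\beta{2d}.
\]
The kernel of $Y$ is bounded by $4|X(x,y)|$, and it vanishes unless $|\hat x_j-\hat y_j|>h$. Since $|\hat x-\hat y|\le2|x-y|/|y-x_0|$, it is supported in $\cR(x_0)$. Therefore $\beta^2/(2d)^2\le\norm Y_2^2\le16\iint_{\cR(x_0)}|X|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
(a) We apply Lemma~\ref{lem:cones} to $X=\eta G$. Here $\norm X\le1$, and $\beta=1$ by Theorem~\ref{thm:main}.

(b) Let $\eta=1/(2T)$ and $X_\lambda=\eta f(H)G(\lambda+i\eta)$. By the spectral theorem,
\[
 \norm{X_\lambda-f(\lambda)\eta G}\le\delta:=\sup_{\mu,\mu'\in\R}\frac{\eta\,|f(\mu)-f(\mu')|}{|\mu-\mu'-i\eta|}.
\]
The number $\delta$ depends only on $f$ and $\eta$. It tends to $0$ with $\eta$, since $f$ is bounded and uniformly continuous. If $|f(\lambda)|\ge5\delta$, Theorem~\ref{thm:main} gives
\[
 \norm{[X_\lambda,S]}\ge|f(\lambda)|-2\delta\ge\tfrac35|f(\lambda)|,\qquad\norm{X_\lambda}\le\tfrac65|f(\lambda)| ,
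\]
so that Lemma~\ref{lem:cones} applies with $\beta=\frac35|f(\lambda)|$.

Next, $X_\lambda=i\eta\int_0^\infty e^{it\lambda-\eta t}e^{-itH}f(H)\,dt$. On bounded sets of $(x,y)$, the kernels $K_t$ are uniformly square integrable by Lemma~\ref{lem:basic}(b). Plancherel's theorem in $t$ and monotone convergence give
\begin{align*}
 \frac1T\int_0^\infty e^{-t/T}\iint_{\cR(x_0)}|K_t|^2\,dx\,dy\,dt&=\frac{2T}\pi\int_\R\iint_{\cR(x_0)}|X_\lambda|^2\,dx\,dy\,d\lambda\\
 &\ge\frac{18}{25\pi}\,\frac T{(8d)^2}\int_{|f|\ge5\delta}|f|^2\,d\lambda .
\end{align*}
The last integral tends to $\norm f_{L^2}^2$ as $T\to\infty$, and $\frac{18}{25\pi}>\frac15$.

(c) If $(Q+\gamma)\times(Q+\gamma')$ meets $\cR(0)$, then $\jp{\gamma'}\le C'\jp{\gamma-\gamma'}$. Under \eqref{eq:SUDL}, we would have
\[
 \sup_t\iint_{\cR(0)}|K_t|^2\,dx\,dy\le C''\sum_{w\in\Z^d}\jp w^{2p+d-2s}<\infty ,
\]
which contradicts (b).
\end{proof}

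\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $m\ge0$ satisfy $m(x+\gamma,y+\gamma)=m(x,y)$ for all $\gamma\in\Z^d$. We decompose the integral in $y$ into unit cubes and translate each cube to $Q$. The variable $x_0\in Q$ then covers $\R^d$, and
\begin{align*}
 \int_Q\iint_{\cR(x_0)}m\,dx\,dy\,dx_0&=\int_Q\int_{\R^d}m(x,y)\,\bigl|\{x_0\in\R^d:|y-x_0|\le24d|x-y|\}\bigr|\,dx\,dy\\
 &=b_d(24d)^d\int_Q\int_{\R^d}|x-y|^d\,m(x,y)\,dx\,dy .
\end{align*}
By stationarity, this applies to $m=\E|G|^2$ and to $m=\E|K_t|^2$. It remains to take expectations in Theorem~\ref{thm:transport}(a),(b) and to integrate over $x_0\in Q$.
\end{proof}

\section{The magnetized Weyl operator}\label{sec:field}
We now prove Theorem~\ref{thm:ac}. The radial field $S$ is replaced by a wall transverse to the magnetic field, and dimensions are counted per unit area of the wall.

Let $\cM$ be the von Neumann algebra of essentially bounded measurable families $X=(X_\omega)$ of operators on $\cH$ that are covariant under the magnetic translations by $\Z^2\times\{0\}$. It carries the faithful, normal and semifinite trace
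\[
 \cT(X)=\E\Tr(\one_CX_\omega\one_C),\qquad C=[0,1)^2\times\R .
\]
For a covariant family of closed subspaces, we write $\cT(\cdot)$ for the trace of its projection. The $\cT$-compact operators form the norm-closed ideal generated by the projections of finite trace. We use two standard facts.
\begin{itemize}
\item[(B1)] If $\Pi\in\cM$ is a projection and $F\in\Pi\cM\Pi$ is invertible modulo $\cT$-compact operators, then $\cT(\ker F)-\cT(\ker F^*)$ is finite and locally constant in $F$ for the operator norm \cite{Breuer}, \cite[App.~B]{PR}.
\item[(B2)] If two projections $p,e\in\cM$ have ranges with trivial intersection, then $\cT(p)\le\cT(1-e)$.
\end{itemize}

Let $H_\perp=\sum_{j\le2}\sigma_j(D_j-\mathbf A_j)$. Its kernel in $L^2(\R^2;\C^2)$ is the lowest Landau level. It has $|b|/2\pi$ states per unit area, and $\sigma_3$ acts on it as a sign $\epsilon$. In this section, $S$ is the scalar function $\epsilon\sgn x_3$, and $W$, $\Pi$, $F$ are defined by \eqref{eq:F} with $H=H_\omega$. We also set $\chi=\one_{|x_3|\le1}$ and $\Phi=\epsilon\max(-1,\min(x_3,1))$.

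\begin{lemma}\label{lem:landau}
For every $z$ with $\Im z>0$, we have $\cT(\ker F)\ge|b|/2\pi$.
\end{lemma}
\begin{proof}
Let $f$ be bounded with compact support. By Lemma~\ref{lem:basic}(b),
\begin{equation}\label{eq:HS}
 \cT\bigl(\chi|f(H)|^2\chi\bigr)=\E\norm{\one_\Lambda f(H_\omega)}_2^2<\infty .
\end{equation}
Thus $\chi f(H)$ is $\cT$-compact, and so is $\chi G$, as a norm limit. The function $S-\Phi$ is supported in $\{|x_3|\le1\}$, and $[G,\Phi]=iG\sigma_3\Phi'G$. Hence $[W,S]$ is $\cT$-compact, and (B1) applies to $F$. Since $V_\omega$ is bounded, $W$ is norm continuous when $V_\omega$ is scaled to $0$ and $z$ is moved to $i$. It suffices to compute the index in that case.

The operator $H_\perp$ anticommutes with $\sigma_3D_3$ and commutes with $S$. Therefore
\[
 \norm{(H_\perp+\sigma_3D_3\mp iS)\Psi}^2=\norm{H_\perp\Psi}^2+\norm{(\sigma_3D_3\mp iS)\Psi}^2 .
\]
An element of the kernel takes values in $\ker H_\perp$, where $\sigma_3=\epsilon$, and solves $\partial_3\Psi=\mp(\sgn x_3)\Psi$. For the upper sign, the kernel is $\ker H_\perp\otimes\C e^{-|x_3|}$. For the lower sign, it is trivial. By Lemma~\ref{lem:kernel}, $\ker F=\ker H_\perp\otimes\C\,\Pi e^{-|x_3|}$ and $\ker F^*=\{0\}$. The index is $|b|/2\pi$.
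\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
Let $J$ be a bounded interval containing $\Delta$, and let $f$ be the indicator function of the $1$-neighborhood of $J$. Let $\lambda\in J$ and $0<\eta\le\frac1{36}$.

\emph{Step 1: zero modes are visible on the wall.} Let $\phi\in\ker F$ and $\Psi=G\phi$. By Lemma~\ref{lem:kernel}, $(H-\lambda)\Psi=i\eta S\Psi$ and $\norm\phi\le2\eta\norm\Psi$. The computation leading to \eqref{eq:virial} gives
\[
 2\eta\ip\Psi{\Phi S\Psi}=\ip\Psi{\sigma_3\Phi'\Psi}\le\norm{\chi\Psi}^2 .
\]
Since $\Phi S\ge1-\chi$, we obtain $2\eta\norm\Psi^2\le(1+2\eta)\norm{\chi\Psi}^2\le2\norm{\chi\Psi}^2$. Hence $\eta^{1/2}\norm{\chi G\phi}\ge\frac12\norm\phi$. Moreover, $\norm{(1-f(H))G}\le1$. The operator $X=\eta^{1/2}\chi f(H)G\in\cM$ thus satisfies
\[
 \norm{X\phi}\ge(\tfrac12-\eta^{1/2})\norm\phi\ge\tfrac13\norm\phi,\qquad\phi\in\ker F .
\]
The range of $\one_{[0,1/9)}(X^*X)$ therefore meets $\ker F$ trivially. By (B2) and Lemma~\ref{lem:landau}, the projection $\one_{[1/9,\infty)}(X^*X)$ has trace at least $|b|/2\pi$. By the polar decomposition, the same holds with $Y=XX^*$ in place of $X^*X$. Consequently,
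\begin{equation}\label{eq:minY}
 \cT\bigl(\min(Y,1)\bigr)\ge\frac{|b|}{18\pi}.
\end{equation}

\emph{Step 2: boundary values.} Let $(e_k)$ be an orthonormal basis of $L^2(\Lambda;\C^2)$, and let $\mu_k$ be the spectral measure of $H_\omega$ in the vector $f(H_\omega)e_k$. Then
\[
 \ip{e_k}{Y_\omega e_k}=u_k(\lambda,\eta):=\int\frac{\eta\,d\mu_k(s)}{(s-\lambda)^2+\eta^2}.
\]
The operator $\min(Y,1)$ equals $\chi\min(Y,1)\chi$, and it is bounded above both by $Y$ and by $1$. Integrating \eqref{eq:minY} over $\Delta$, we get
\begin{equation}\label{eq:Poisson}
 \frac{|b|}{18\pi}|\Delta|\le\E\sum_k\int_\Delta\min\bigl(u_k(\lambda,\eta),1\bigr)\,d\lambda .
\end{equation}
By Fatou's theorem on Poisson integrals, $u_k(\lambda,\eta)\to\pi\mu_k'(\lambda)$ as $\eta\to0$ for almost every $\lambda$, where $\mu_k'$ is the density of the absolutely continuous part $\mu_k^{\rm ac}$. By bounded convergence, each integral in \eqref{eq:Poisson} tends to a limit that is at most $\pi\mu_k^{\rm ac}(\Delta)$. Each integral is also at most $\pi\norm{f(H_\omega)e_k}^2$, and the sum of these bounds has finite expectation by \eqref{eq:HS}. Dominated convergence gives $|b||\Delta|/(18\pi)\le\pi\,\E\sum_k\mu_k^{\rm ac}(\Delta)$, which is \eqref{eq:ac}.

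\emph{Step 3: the almost sure statement.} Let $\Sigma_\omega$ be an essential support of the absolutely continuous spectrum of $H_\omega$. For each interval $J$ with rational endpoints, $|\Sigma_\omega\cap J|$ is a random variable invariant under the translations. By ergodicity, it is almost surely constant. Hence $\Sigma_\omega$ almost surely coincides with a fixed Borel set $\Sigma$, up to a Lebesgue null set. For $\Delta=J\setminus\Sigma$, the left-hand side of \eqref{eq:ac} vanishes, so that $|J\setminus\Sigma|=0$.
\end{proof}

\appendix
\section{Self-adjointness and local compactness}\label{sec:app}
\begin{lemma}\label{lem:basic}
Assume (A1).
\\[1mm]
(a) $H$ is essentially self-adjoint on $C_c^\infty$, with $\cD(H)=\{\psi\in L^2:H\psi\in L^2\}\subset H^1_{\rm loc}$. Bounded Lipschitz functions $\zeta$ preserve $\cD(H)$, and $[H,\zeta]=-ia(x,\nabla\zeta)$.
\\[1mm]
(b) Let $\chi$ and $f$ be bounded Borel functions with compact support on $\R^d$ and on $\R$. Then $\chi G\in\mathfrak S_4$ and $\chi f(H)\in\mathfrak S_2$, with bounds that depend on $V$ only through its supremum near the support of $\chi$. The kernel of $G$ is locally square integrable off the diagonal.
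\\[1mm]
(c) The commutators $[G,\hat x_j]$ are compact. So are the commutators $[g(D),\hat x_j]$, for every continuous function $g$ vanishing at infinity.
\end{lemma}
\begin{proof}
(a) This is classical; see \cite{Chernoff} for the smooth case. If $\psi$ and $H\psi$ are in $L^2$, then $\psi\in H^1_{\rm loc}$ by interior elliptic regularity, since $V$ is locally bounded. The commutator formula follows. For a cut-off $\zeta\in C_c^\infty$ equal to $1$ near $0$, the commutator of $H$ with $\zeta(\cdot/R)$ has norm $O(v/R)$. Hence $\zeta(\cdot/R)\psi\to\psi$ in the graph norm, and these compactly supported $H^1$ functions can be mollified. The minimal and maximal operators therefore coincide.

(b) We may assume that $\chi$ is smooth. By interior estimates, $\chi G$ maps $L^2$ boundedly into $H^1_0$ of a ball. The embedding of this space into $L^2$ belongs to $\mathfrak S_4$, because $d<4$. If $\tilde\chi\in C_c^\infty$ equals $1$ on the support of $\chi$, then
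\[
 \chi G=\chi G\tilde\chi+\chi G[H,\tilde\chi]G .
\]
The last term is a product of two operators in $\mathfrak S_4$. Thus $\chi G(1-\tilde\chi)\in\mathfrak S_2$, which gives the statement on the kernel. Multiplying the identity on the right by $G$ shows that $\chi G^2\in\mathfrak S_2$. Hence $\chi f(H)=\chi G^2(H-z)^2f(H)\in\mathfrak S_2$.

(c) We write $\hat x_j=\zeta_1+\zeta_2$, where $\zeta_1$ is bounded with compact support, and $\zeta_2$ is smooth and bounded with $\nabla\zeta_2\to0$ at infinity. By (b), $[G,\zeta_1]$ is compact, and $[G,\zeta_2]=iG\,a(x,\nabla\zeta_2)\,G$ is a norm limit of compact operators.

The functions $g\in C_0(\R^d)$ for which $[g(D),\hat x_j]$ is compact form a closed $*$-subalgebra. By the first statement for $H=\sigma\cdot D$, it contains the entries of $(\sigma\cdot k\pm i)^{-1}$, and hence $(1+|k|^2)^{-1}$ and $k_l(1+|k|^2)^{-1}$. By the Stone--Weierstrass theorem, it is all of $C_0(\R^d)$.
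\end{proof}

\end{document}
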